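\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\|#1\|}

\title{Boundary singularities of positive solutions of $-\Delta u=u^q$\\
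at the higher critical exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider positive solutions of $-\Delta u=u^q$, $q>(N+2)/(N-2)$, defined near
a boundary point of a smooth domain of $\RR^N$ and vanishing on the boundary
except at that point. For every exponent $q=(n+2)/(n-2)$ with $n\in\{3,\dots,N-1\}$
we construct, outside a ball, such a solution which blows up faster than the
scale-invariant rate. For all other $q$ we prove that the classification of
Bidaut-V\'eron, Ponce and V\'eron holds in every smooth domain with no growth
assumption. This determines exactly when their hypothesis can be dropped.

\medskip\noindent\textbf{R\'esum\'e.}
Nous d\'eterminons les exposants surcritiques pour lesquels les singularit\'es
isol\'ees au bord des solutions locales positives de $-\Delta u=u^q$ se classent
sans hypoth\`ese de croissance.
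\end{abstract}

\section*{Version fran\c{c}aise abr\'eg\'ee}
Soient $q>(N+2)/(N-2)$ et $n=2(q+1)/(q-1)$. Si $n$ est entier, le
Th\'eor\`eme~\ref{ThA} fournit, \`a l'ext\'erieur d'une boule, une solution de
\eqref{P} qui ne v\'erifie pas \eqref{bound}. Si $n$ n'est pas entier, le
Th\'eor\`eme~\ref{ThB} \'etablit \eqref{bound} dans tout domaine r\'egulier et
d\'ecrit toutes les singularit\'es.

\section{Introduction and main results}

Let $\Omega\subset\RR^N$, $N\ge4$, be a smooth domain whose boundary passes through
$0$, with inner normal $e_N$ there. Given $q>1$, we consider functions $u$, of class
$C^2$ inside and continuous up to $\partial\Omega\setminus\{0\}$, such that
\begin{equation}\label{P}
\left\{
\begin{alignedat}{2}
-\Delta u&=u^q,\quad u\ge0&&\quad\text{in }\Omega\cap B_{r_0},\\
u&=0&&\quad\text{on }(\partial\Omega\cap B_{r_0})\setminus\{0\},
\end{alignedat}\right.
\end{equation}
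for some $r_0>0$. We extend $u$ by zero outside $\Omega$. Our question is for which $q$
the behavior of $u$ at $0$ can be classified without assuming a growth bound. Set
\[
q_1=\frac{N+1}{N-1},\quad q_2=\frac{N+2}{N-2},\quad q_3=\frac{N+1}{N-3},\qquad
m=\frac2{q-1},\quad n=\frac{2(q+1)}{q-1},\quad k=N-n.
\]
Thus $q=(n+2)/(n-2)$, and $q_2$, $q_3$ correspond to $k=0$, $k=1$.

The separable solutions $r^{-m}\omega(\sigma)$ in the half-space are given by
\begin{equation}\label{sphere}
-\Delta'\omega+m(N-2-m)\omega=\omega^q\ \text{ in }S^{N-1}_+,\qquad
\omega=0\ \text{ on }\partial S^{N-1}_+.
\end{equation}
Bidaut-V\'eron, Ponce and V\'eron \cite{BPV1}, \cite[Theorem 1.1]{BPV2} proved that
\eqref{sphere} has exactly one positive solution $\omega_0$ if $q_1<q<q_3$, and none
otherwise. Their main theorem \cite[Theorem 1.3]{BPV1} describes, for $q\ge q_1$ and
$q\ne q_2$, the solutions which satisfy
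\begin{equation}\label{bound}
u(x)\le C|x|^{-m}\quad\text{near }0.
\end{equation}
When $q\ge q_3$ these are continuous at $0$. When $q_1<q<q_3$ they are either
continuous at $0$ or such that
\begin{equation}\label{limit}
r^mu(r\sigma)\to\omega_0(\sigma)\quad\text{as }r\to0,\text{ uniformly on }S^{N-1}_+.
\end{equation}
The same authors established \eqref{bound} for $q<q_2$. In that range singular
solutions have been constructed by del Pino--Musso--Pacard \cite{DMP1},
Ao--Katayama--Wei \cite{AKW} and Song--Zou \cite{SZ}. The case $q=q_2$ was studied by
Xiong \cite{X}. Wang--Xiong \cite[Theorem 1.1]{WX} showed that the classification
fails there, since the half-space carries solutions for which $r^mu$ is periodic and
nonconstant in $\log r$.

These works leave open whether \eqref{bound} is needed when $q>q_2$. Our main result
shows that it is needed at the Sobolev exponent of every lower dimension.

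\begin{theorem}\label{ThA}
Let $n\in\{3,\dots,N-1\}$, $q=(n+2)/(n-2)$ and $\Omega=\{|x+e_N|>1\}$. Put
\[
a=8\ \text{ if }n=3,\qquad a=6\ \text{ if }n=4,\qquad
a=\frac{2(n-3)}{n-4}\ \text{ if }n\ge5.
\]
Then \eqref{P} has a positive solution such that, for small $r$,
\[
C^{-1}r^{-am}\le\max_{|x|=r}u(x)\le Cr^{-am}.
\]
In each cone $\{x_N\ge\varepsilon|x|\}$, $\varepsilon>0$, this solution is comparable
near $0$ to $\dist(x,\partial\Omega)$.
\end{theorem}

All these exponents satisfy $q\ge q_3$, where \eqref{bound} would force continuity.
They include $q=5$ for $N\ge4$ and $q=3$ for $N\ge5$. The next theorem shows that no
other supercritical exponent behaves in this way.

\begin{theorem}\label{ThB}
Assume that $q>q_2$ and that $n$ is not an integer. Then, in any smooth domain, every
solution $u$ of \eqref{P} satisfies \eqref{bound}. Moreover:

$(i)$ if $q<q_3$, either $u$ is continuous at $0$ or \eqref{limit} holds;

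$(ii)$ if $q>q_3$, $u$ is continuous at $0$.
\end{theorem}

Adding the result of \cite{WX} for $n=N$, we obtain

\begin{corollary}
Let $q\ge q_2$. The classification above holds for all solutions of \eqref{P} in all
smooth domains if and only if $2(q+1)/(q-1)$ is not an integer.
\end{corollary}

\begin{remark}
Problem \eqref{P} is local. Theorem~\ref{ThB} covers in particular the solutions of
\cite{BPV1}, which vanish on all of $\partial\Omega\setminus\{0\}$. Restricted to a
small smooth subdomain, the solution of Theorem~\ref{ThA} has boundary data which vanish
near $0$ but not everywhere; nonzero data are also allowed in \cite{BPV2}. We do not
know whether this singularity can occur with zero data on the whole punctured boundary.
\end{remark}

\begin{remark}
The solution of Theorem~\ref{ThA} is a tube of $n$-dimensional Aubin--Talenti bubbles
close to a $k$-plane tangent to the ball. At distance $s$ from $0$, the tube has width
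$s^a$ and lies at distance of order $s^2$ from the boundary. Concentration near boundary
submanifolds, for families of smooth solutions as $q$ approaches these exponents, was
found by del Pino--Musso--Pacard \cite{DMP2} and Deng--Mahmoudi--Musso \cite{DMM}; see
\cite{DMW} for a parabolic analogue. Here $q$ is fixed and the tube pinches off at one
point. We first solve the equation to arbitrarily high order and then correct in a space
with a large weight, a strategy used for wave equations by Krieger--Schlag--Tataru
\cite{KST}.

For Theorem~\ref{ThB} we adapt to the boundary Pacard's monotonicity formula \cite{Pa}
and the use of Marstrand's theorem by Wang--Wei \cite{WW}. This requires finite energy,
which we obtain by splitting level sets into intervals, as in continuous Steiner
symmetrization \cite{Br,CHVY}.
\end{remark}

\section{The proofs}

\subsection{Notation for Theorem \ref{ThA}}

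Write $x=(y,z)\in\RR^k\times\RR^n$, $s=|y|$, $r=|x|$ and
$\partial_n=\partial/\partial z_n$, where $z_n=x_N$. Here $m=(n-2)/2$. Functions on
$\Omega$ are assumed invariant under orthogonal maps of $y$ and of
$(z_1,\dots,z_{n-1})$. All statements hold in a neighborhood of $0$, which may shrink
finitely many times. Let
\[
U_\mu(z)=c_n\mu^m(\mu^2+|z|^2)^{-m},\qquad c_n=(n(n-2))^{m/2},\qquad V_\mu=qU_\mu^{q-1},
\]
so that $-\Delta_zU_\mu=U_\mu^q$. Recall (see \cite{BE}) that $\Delta+V_1$ has exactly one
positive eigenvalue on $\RR^n$, which is simple, with eigenfunction $Y>0$. Its decaying
null solutions are spanned by the $\partial_iU_1$ and $\partial_\mu U_\mu|_{\mu=1}$.

We have $\Omega=\{p>0\}$, where
\[
p=r^2+2z_n;\qquad\text{we also set}\quad \ell=r^a+|z|,\quad d=r^2+|z|.
\]
Define the core $\cC=\{|z|\le s^2/8\}$ and the shell $\cS=\{s^2/8\le|z|\le s^2/4\}$. Fix a
cutoff $\chi_*$ equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$, and put
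\[
\chi=\chi_*(|z|/s^2),\qquad\chi_1=\chi_*(2|z|/s^2),\qquad\zeta=\chi_*(|z|/s).
\]
Then $p\lesssim d\lesssim r$ everywhere, $p\asymp d\asymp r^2$ in $\cC\cup\cS$, and
$\ell\asymp d\asymp|z|$ where $|z|\gtrsim s^2$.

The vector field $X=x\cdot\nabla+z_n(1+z_n)^{-1}\partial_n$ satisfies $Xp=2p$. We write
\[
f=O_*(W)\quad\text{if}\quad|\nabla^iX^jf|\le C_{ij}\min(p,\ell)^{-i}\,W
\quad\text{for all }i,j\ge0,
\]
and $f=O_\sharp(W)$ if this holds with $p$ instead of $\min(p,\ell)$. For a function of
$s$ alone, $O_*(W)$ means $(s\partial_s)^jf=O(W|_{z=0})$ for all $j$. Since
$X=s\partial_s+O(|z|)\nabla_z$, in $\cC\cup\cS$ a derivative $\partial_s$ costs a factor
$r^{-1}$. A derivative $\partial_z$ costs $\ell^{-1}$, or $d^{-1}$ for $O_\sharp$. In
particular $f=O_\sharp(r^c)$ implies $f-f(y,0)=O_*(r^c\ell/d)$ in $\cC$.

We use the constants and weights
\begin{gather*}
\theta=\frac{a-2}{12},\qquad\gamma=\theta\Big(1-\frac1{2n}\Big),\qquad
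\nu=\frac13\ \text{ if }n\le4,\qquad\nu=\frac1{24}\ \text{ if }n\ge5,\\
D=r^{m(a-4)},\qquad\Lambda_0=D\Big(\frac{r^2}d\Big)^{n-1-\theta},\qquad
\Lambda=\Lambda_0\Big(\frac\ell d\Big)^\nu,\qquad g_0=r^{(a-2)(n-2+\nu)-a}\le1.
\end{gather*}
A function \emph{has order $\beta$} if it is $O_*(r^\beta\Lambda\ell^{-2})$. If
$\mu\asymp s^a$, then $U_\mu\asymp D(d/\ell)^{n-2}$ and $V_\mu\asymp r^{2a}\ell^{-4}$ in
$\cC$. Using $r^a\le\ell\lesssim r^2$, we find in $\cC$
\begin{gather}
g_0U_\mu/\ell\lesssim\Lambda\ell^{-2},\qquad D/\ell\lesssim r^2\Lambda\ell^{-2},\label{w1}\\
V_\mu D/U_\mu\lesssim V_\mu\ell/d\lesssim r^{a-2}\ell^{-2},\qquad
V_\mu D\ell/d\lesssim r^\theta\Lambda\ell^{-2},\label{w2}\\
U_\mu/r^2\lesssim r^\theta\Lambda\ell^{-2}\ \text{ if }n\le4,\qquad
U_\mu/r^2\lesssim D\ell^{-2}\lesssim r^{-\theta/2}\Lambda\ell^{-2}\ \text{ if }n\ge5.\label{w3}
\end{gather}

The center of the tube will be a graph $z=\delta(s)e_n$ with $\delta=O_*(s^{2+\gamma})$.
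Let $\vartheta=\arctan\delta'$ and
\[
T_\delta(y,z)=(y,z)+\chi\,\Big(-z_n\sin\vartheta\,\frac ys,\
\big(\delta+z_n(\cos\vartheta-1)\big)e_n\Big).
\]
Near $0$ this is a diffeomorphism of $\Omega$, equal to the identity outside
$\cC\cup\cS$. Let $\Delta_\delta$ be the pull-back of $\Delta$ by $T_\delta$. In $\cC$ the
pulled-back metric is $A^2ds^2+(s-z_n\sin\vartheta)^2g_{S^{k-1}}+dz^2$, with
$A=1/\cos\vartheta-z_n\vartheta'$. The Jacobian there is
$J=A(1-z_ns^{-1}\sin\vartheta)^{k-1}$, and
\begin{equation}\label{Lap}
\Delta_\delta f=\frac{\partial_s(Js^{k-1}A^{-2}\partial_sf)}{Js^{k-1}}
+\Delta_zf+H\partial_nf,\qquad
H=\partial_n\log J=-\frac{\vartheta'}A-\frac{(k-1)\sin\vartheta}{s-z_n\sin\vartheta}.
\end{equation}
Consequently, if $f=O_*(W)$, then $(\Delta_\delta-\Delta_z)f=O_*(W/\ell)$ in $\cC$. If
also $\delta_1=O_*(s^{2+c})$ with $c\ge\gamma$, then
\begin{equation}\label{var}
(\Delta_{\delta+\delta_1}-\Delta_\delta)f=
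\begin{cases}
-(\Delta_y\delta_1)\,\partial_nf+O_*(r^{c+2}W/\ell)&\text{in }\cC,\\
O_*(r^cW/d^2)&\text{in }\cS.
\end{cases}
\end{equation}

\subsection{Two linear problems}

\begin{lemma}\label{outer}
Let $f=O_\sharp(r^\lambda d^{\theta-n-1})$, where $\lambda+\theta-n$ is positive and not an
integer. Then $\Delta\psi=f$ has a solution $\psi=O_\sharp(r^\lambda p\,d^{\theta-n})$ in
$\Omega$ near $0$.
\end{lemma}

\begin{proof}
An inversion with center $-2e_N$ and a reflection map $\Omega$ onto $\RR^N_+$, fix $0$, and
turn $p$ into a smooth positive multiple of $x_N$. After a Kelvin transform we may work in
$\RR^N_+$, with $f$ cut off outside a small ball. The field $X$ is still smooth, tangent to
the boundary and zero at $0$. The function $d$ is Lipschitz and
$x_N\lesssim d\lesssim r$. The integral of $d^{\theta-n}$ over any ball of radius $t$ is
$O(t^{k+\theta})$.

The Green function is $G=x_Nx_N'g$, where
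$g=c\int_0^1(|x-x'|^2+4tx_Nx_N')^{-N/2}dt$. Let $g_l$ be the term of degree $l$ in the
Taylor expansion of $g$ at $x=0$; then $x_Ng_l$ is harmonic in $x$. Take the integer $L$
with $L-1<\lambda+\theta-n<L$, and set
\[
\psi(x)=-\int x_Nx_N'\Big(g-\sum_{l<L}g_l\Big)f(x')\,dx'.
\]
For $|x'|\ge Cr$ the kernel is $O(x_Nd(x')|x'|^{-N}(r/|x'|)^l)$ with $l=L$. For
$|x'|\le Cr$ the subtracted terms satisfy this bound with $l<L$, and for $|x'|\le r/2$ so
does $G$, with $l=0$. A dyadic region $|x'|\asymp t$ contributes
$x_Nt^{\lambda+\theta-n}(r/t)^l$, and each of these sums is $O(x_Nr^{\lambda+\theta-n})$.

It remains to integrate $Gf$ over $|x'|\asymp r$. Since $G\lesssim x_N|x-x'|^{1-N}$, the
ball $|x-x'|\le cd(x)$ contributes $O(x_Nr^\lambda d^{\theta-n})$. A region
$|x-x'|\asymp t\ge cd(x)$ contributes $O(x_Nr^\lambda t^{\theta-n})$. Hence
$|\psi|\lesssim x_Nr^\lambda d^{\theta-n}$.

Changing variables by the flow of $X$, we obtain $X^j\psi$ by applying
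$(X_x+X_{x'}+\operatorname{div}X(x'))^j$ to the integrand. Every power of $X_x+X_{x'}$ maps
each of $x_N$, $x_N'$ and $|x-x'|^2$ to a function bounded by a multiple of it, and
$|X|\lesssim r$. So all the kernel bounds persist, and $X^j\psi$ obeys the same estimate as
$\psi$. Finally, $\Delta X^j\psi-X^jf$ is a combination, with smooth coefficients, of
derivatives of order at most two of the $X^i\psi$, $i<j$. Interior estimates on balls of
radius $x_N/2$ and induction on $j$ give the remaining derivatives.
\end{proof}

\begin{lemma}\label{inner}
Let $\mu=O_*(s^a)$, $\mu\asymp s^a$. Let $0<\tau<1$, or $\tau=-1$ and $n\ge5$. Assume that
\[
(s\partial_s)^j\nabla_z^if=O\big(s^c(s^a+|z|)^{\tau-2-i}\big)
\quad\text{for all }z\in\RR^n\text{ and all }i,j.
\]
Assume also that $f(s,\cdot)$ is orthogonal to $\partial_nU_\mu$ and, if $\tau=-1$, to
$\partial_\mu U_\mu$. Then $(\Delta_z+V_\mu)\phi=f$ has a solution satisfying the same
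bounds with $\tau$ in place of $\tau-2$.
\end{lemma}

\begin{proof}
Let $C^{i,\alpha}_\tau(\RR^n)$ be the weighted H\"older space of functions growing like
$|\xi|^\tau$. Since $\tau$ is not the degree of a homogeneous harmonic function on
$\RR^n\setminus\{0\}$, the operator
$\Delta+V_1:C^{2,\alpha}_\tau\to C^{0,\alpha}_{\tau-2}$ is Fredholm. Its range is the
annihilator of the null solutions which are $O(|\xi|^{2-n-\tau})$; see \cite{LM}. These are
the $\partial_iU_1$, together with $\partial_\mu U_\mu|_{\mu=1}$ if $\tau=-1$. The conditions
with $i<n$ hold by symmetry. Fix a bounded right inverse on the range, made
$O(n)$-equivariant by averaging, and apply it in the variable $\xi=z/\mu(s)$. It commutes
with $s\partial_s$ at fixed $\xi$, and Schauder estimates give the higher
$\xi$-derivatives.
\end{proof}

\subsection{Approximate solutions}

Let $Q=|z|^2+s^2p$ and
\[
\Gamma=c_n\zeta\,(|z|^{-2m}-Q^{-m}),\qquad\Theta=\Gamma-c_n\chi|z|^{-2m},\qquad
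h=1-(1+p)^{1-N/2}.
\]
Thus $\Gamma\ge0$ is the tail of a bubble minus its image across the boundary. In $\cC$ we
have $\Theta=-c_nQ^{-m}$, so $\Theta(y,0)=-c_ns^{-4m}$. The function $h$ is harmonic,
$h\asymp p$ and $h=O_\sharp(p)$. Note that
\[
|z|^{-2m}-Q^{-m}=ms^2p\int_0^1(|z|^2+ts^2p)^{-n/2}dt,\qquad
\Delta_zQ^{-m}=-n(n-2)s^6Q^{-m-2}.
\]
Let $\sigma(s)=O_*(s^{c+am})$. These formulas give
$\sigma\Theta=O_\sharp(r^cD(r^2/d)^{n-1}p/d)$. They also show that $\Delta(\sigma\Theta)$ in
$\cC$ and $\Delta(\sigma\Gamma)$ outside $\cC$ are $O_*(r^{c+am}d^{1-n})$. Hence
\begin{equation}\label{tail}
\Delta(\sigma\Theta)\text{ in }\cC\quad\text{and}\quad
\Delta(\sigma\Gamma)\text{ outside }\cC\quad\text{have order }c+\theta.
\end{equation}

We now choose the width $\mu_0\asymp s^a$. If $n\le4$, define it by
$c_n\mu_0^m=s^{4m}h(y,0)$, and put $\phi_0=0$. If $n\ge5$, let $\mu_0=c_*s^a$ and
\[
f_*=\Delta_yU_{\mu_0}-c_n\mu_0^ms^{-4m}V_{\mu_0}.
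\]
Since $\int(\partial_\mu U_\mu)^2dz$ is finite and independent of $\mu$, and
$\int V_\mu\partial_\mu U_\mu\,dz=m\mu^{m-1}\int U_1^q$,
\[
\int f_*\,\partial_\mu U_{\mu_0}\,dz=c'\Delta_y\mu_0-c''\mu_0^{n-3}s^{4-2n},\qquad c',c''>0.
\]
By the choice of $a$, both terms are positive multiples of $s^{a-2}$, and they cancel for a
unique $c_*>0$. The function $f_*$ is $s^{m(a-4)}\mu_0^{-2}$ times a radial function of
$\xi=z/\mu_0$ which is $O(|\xi|^{-3})$. Lemma~\ref{inner} gives a solution of
$(\Delta_z+V_{\mu_0})\phi_0=-f_*$ of the form
\[
\phi_0=s^{m(a-4)}\Phi(z/\mu_0)=O_*(Dr^a/\ell),\qquad\Phi\text{ radial}.
\]

Call $(\mu,\delta,v)$ \emph{admissible} if
\[
\mu=\mu_0(1+O_*(s^\gamma)),\qquad\delta=O_*(s^{2+\gamma}g_0),\qquad
v=O_*(r^\gamma\Lambda_0\,p/d),
\]
and if, when $n\le4$, also $v=O_*(r^\gamma\Lambda)$ in $\cC$. For such a triple put
\[
w=\chi U_\mu+\mu_0^m\Theta+h+\chi\phi_0+v,\qquad E=\Delta_\delta w+w^q.
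\]
In $\cC$ we have
\begin{equation}\label{core}
w-U_\mu=O_*(D),\qquad\text{and}\quad
w-U_\mu=O_*(D\ell/d+r^\gamma\Lambda)\ \text{ if }n\le4.
\end{equation}
Let $\cU=U_\mu$ in $\cC$, and $\cU=p(1+P)$ outside $\cC$, where $P=Dr^{2n-2}d^{-n}$. Then
\begin{equation}\label{pos}
w\asymp\cU,\qquad w=O_*(\cU),\qquad\text{and}\quad
\cU^{q-1}\lesssim r^\theta d^{-2}\ \text{ outside }\cC.
\end{equation}
In $\cC\cup\cS$ the lower bound for $w$ follows from $Q\ge9|z|^2$ and $Q\asymp s^4$.
Elsewhere, observe that the number $m(a-4)+n-3$ equals $2$, $3$ or $2/(n-4)$ according as
$n=3$, $n=4$ or $n\ge5$. Therefore
\begin{equation}\label{expo}
0<m(a-4)+n-3\le q,
\end{equation}
and $P\le r(r/d)^n$. This shows that $\mu_0^m\Gamma+h\asymp\cU$, and that
\[
|v|/\cU\lesssim r^\gamma(d/r^2)^\theta\min(1,P)\le r^\gamma(d/r^2)^\theta P^{\theta/n}
\le r^{\theta/(2n)}.
\]
The last bound in \eqref{pos} follows from $(pP)^{q-1}\lesssim r^{2a}d^{-4}$. By
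\eqref{pos}, $w^t=O_*(\cU^t)$ for every real $t$. Taylor expansions of the nonlinearity are
thus valid in the sense of $O_*$.

\begin{proposition}\label{approx}
For every $K$ there is an admissible triple such that $E=O_*(r^K)$.
\end{proposition}

\begin{proof}
\emph{Step 0: the triple $(\mu_0,0,0)$ has an error of order $\theta$.}
By \eqref{w1}, \eqref{w2} and \eqref{tail}, up to terms of order $\theta$,
\[
E=\Delta_yU_{\mu_0}+V_{\mu_0}\big(h(y,0)-c_n\mu_0^ms^{-4m}\big)+(\Delta_z+V_{\mu_0})\phi_0
\quad\text{in }\cC.
\]
This is $\Delta_yU_{\mu_0}$ if $n\le4$, and $V_{\mu_0}h(y,0)=O_*(r^2D\ell^{-2})$ if $n\ge5$.
Both have order $\theta$ by \eqref{w3}. Outside $\cC$ we have
$w=\mu_0^m\Gamma+h+\chi\,O_*(r^{a-2}D)$, so $\Delta w$ has order $\theta$. So does
$w^q=O_*(p^q+(pP)^q)$, because $pP\lesssim\Lambda_0$ and, by \eqref{expo},
$p^q\lesssim r^q\lesssim r^\theta\Lambda_0d^{-2}$.

Suppose now that $E$ has order $\beta\ge\theta$. The next two steps raise the order to
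$\beta+\theta/4$, which suffices.

\smallskip
\emph{Step 1: moving the center.} Let
\[
g(s)=\int\chi_1E\,\partial_nU_\mu\,dz\Big/\int(\partial_nU_\mu)^2dz.
\]
The denominator is constant. The numerator is
$O_*(s^\beta D\mu^{m-1}(\mu/s^2)^\nu)=O_*(s^\beta g_0)$. Integrating from $s=0$, solve
$\Delta_y\delta_1=g$ with $\delta_1=O_*(s^{2+\beta}g_0)$. By Lemma~\ref{inner} with
$\tau=\nu$, solve
\[
(\Delta_z+V_\mu)\phi=g\,\partial_nU_\mu-\chi_1E,\qquad
\phi=O_*(r^\beta\Lambda)\text{ in }\cC\cup\cS.
\]
The triple $(\mu,\delta+\delta_1,v+\chi\phi)$ is admissible. By \eqref{var} and
\eqref{core}, its error in $\cC$ is
\[
(1-\chi_1)E+O_*\Big(\frac{r^\beta D}\ell+\frac{r^{\beta+2}g_0U_\mu}\ell
+\frac{r^\beta\Lambda}\ell+r^\beta\Lambda\frac{V_\mu D}{U_\mu}\Big).
\]
The remainder has order $\beta+\theta$ by \eqref{w1} and \eqref{w2}. In $\cS$ the error
still has order $\beta$, and elsewhere it is unchanged. We keep the names $(\mu,\delta,v)$,
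$w$, $E$ for the new objects. Cutting off where $|z|\asymp s^2$, we can write
\[
E=E_1+(\text{order }\beta+\theta),\qquad E_1=O_\sharp(r^\beta\Lambda_0d^{-2}).
\]

\emph{Step 2: changing the width.} Decrease $\beta$ slightly, keeping $\beta>\gamma$, so as
to avoid a discrete set of values. By Lemma~\ref{outer} and \eqref{expo}, there is
$\psi=O_\sharp(r^\beta\Lambda_0p/d)$ with $\Delta\psi=-E_1$. Let
$b(s)=\psi(y,0)=O_*(s^\beta D)$. We shall choose
\[
\hat\mu=\mu+O_*(s^{\beta+a}),\qquad\phi=O_*(r^{\beta+a}D/\ell).
\]
With $\sigma=\hat\mu^m-\mu^m$, the new triple is
$(\hat\mu,\delta,v+\psi+\sigma\Theta+\chi\phi)$.

Outside $\cC$ the increment of $w$ is $\psi+\sigma\Gamma+\chi\,O_*(r^{\beta+a-2}D)$. By
\eqref{var}, \eqref{tail} and \eqref{pos}, the new error has order $\beta+\gamma$ there. In
$\cC$ we use the equations of $U_\mu$ and $U_{\hat\mu}$, together with \eqref{w1},
\eqref{w2}, \eqref{var} and \eqref{tail}. Up to terms of order $\beta+\gamma$, the new error
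is
\begin{equation}\label{new}
\Delta_y(U_{\hat\mu}-U_\mu)+(V_{\hat\mu}-V_\mu)(w-U_\mu)
+V_{\hat\mu}\,(b-c_n\sigma s^{-4m})+(\Delta_z+V_{\hat\mu})\phi.
\end{equation}

If $n\le4$, take $\phi=0$ and $\sigma=s^{4m}b/c_n$. Then \eqref{new} has order
$\beta+\gamma$, by \eqref{w2}, \eqref{w3} and \eqref{core}. Moreover $\psi+\sigma\Theta$
vanishes at $z=0$, so it is $O_*(r^\beta D\ell/d)$ in $\cC$. The new triple is therefore
admissible.

If $n\ge5$, write $\hat\mu=\mu+t(s)\mu_0$. In \eqref{new} we linearize in $t$, replace $\mu$
by $\mu_0$, and replace $w-U_\mu$ by $\phi_0-c_n\mu_0^ms^{-4m}$. This costs
$O_*(r^{\beta+\gamma}D\ell^{-2})$, which by \eqref{w3} has order
$\beta+\gamma-\theta/2\ge\beta+\theta/3$. What remains is $(\Delta_z+V_{\mu_0})\phi+f$, where
\[
f=bV_{\mu_0}+s^{m(a-4)}\mu_0^{-2}\sum_{i=0}^2\big((s\partial_s)^it\big)\,f_i(z/\mu_0).
\]
The $f_i$ are fixed radial functions with $\nabla^jf_i=O((1+|\xi|)^{-3-j})$, and $f_2$ is a
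positive multiple of $\partial_\mu U_\mu|_{\mu=1}$. Hence the condition
$\int f\,\partial_\mu U_{\mu_0}dz=0$ is a second order Euler equation for $t$, with fixed
coefficients and right-hand side $O_*(s^\beta)$. It has a solution $t=O_*(s^\beta)$ as long
as $\beta$ is not the real part of an indicial root. Lemma~\ref{inner} with $\tau=-1$ now
gives $\phi$, of the required size, with $(\Delta_z+V_{\mu_0})\phi=-f$.
\end{proof}

\subsection{A weighted estimate for the linearized operator}

Take a triple from Proposition~\ref{approx} with $K\ge1$. Put
$\bar u=w\circ T_\delta^{-1}$, $L=\Delta+q\bar u^{q-1}$ and $V=qw^{q-1}$. Unmarked norms
are $L^2$ norms.

\begin{proposition}\label{carl}
There is $M_0=M_0(N,n)$ with the following property. If $M\ge M_0$ and
$M-N/2\notin\mathbb Z$, there are $r_0,C>0$ such that
\[
\norm{r^{M-1}\varphi}\le C\norm{r^{M+1}L\varphi}
\]
for all invariant $\varphi\in H^2\cap H^1_0(\Omega)$ with compact support in
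$B_{r_0}\setminus\{0\}$.
\end{proposition}

In this subsection the constants in $\lesssim$ depend only on $N$ and $n$, once $r_0$ is
small in terms of $M$ and the triple. This is possible because $\mu/\mu_0-1$, $\delta/s^2$,
$v/\cU$ and $E$ all carry a positive power of $r$.

We first work on a slice $\{y\}\times\RR^n$. Let $\fa=1+\chi(A^{-2}-1)$ and
\begin{gather*}
\fq(f)=\int(|\nabla_zf|^2-\chi Vf^2)\,dz,\qquad\langle f,g\rangle=\int\fa fg\,dz,\\
\norm f_s^2=\int_{|z|<s^2}f^2dz,\qquad
[f]^2=\int_{|z|>s^2/16}\Big(|\nabla_zf|^2+\frac{f^2}{|z|^2}\Big)dz.
\end{gather*}
Let $Y_s>0$ be the ground state of $(\Delta_z+\chi V)Y_s=\kappa_0^2\fa Y_s$, with
$\norm{Y_s}=\norm Y$. In the variable $\xi=z/\mu$, the coefficients of this problem converge
uniformly to those of the problem for $Y$, and their $(s\partial_s)$-derivatives are
bounded. Apply the implicit function theorem to this simple isolated eigenvalue, in $H^2$
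with a small exponential weight. We get $\kappa_0\asymp1/\mu$ and
$|s\kappa_0'|\lesssim\kappa_0$, together with uniform exponential decay in $\xi$ of $Y_s$
and of its first two $(s\partial_s)$-derivatives.

Put $\kappa_1=\kappa_2=0$ and
\[
Z_0=\chi_1Y_s,\qquad Z_1=\chi_1J^{1/2}\partial_nw,\qquad
Z_2=\chi_1J^{1/2}\mu^{-1}(z\cdot\nabla_zw+mw).
\]
\emph{The index $j=2$ is used only when $n\ge5$.} By \eqref{core}, the functions
$\mu^{n/2}Z_j(s,\mu\xi)$ converge in $L^2$ to the mutually orthogonal functions $Y$,
$\partial_nU_1$ and $-\partial_\mu U_\mu|_{\mu=1}$. Also
$\norm{(s\partial_s)^iZ_j}_s\lesssim1$ for $i\le2$. We claim that
\begin{equation}\label{modes}
[Z_j]\lesssim s^{-1},\qquad
|\fq(f,Z_j)+\kappa_j^2\langle f,Z_j\rangle|\lesssim s^{-2}\norm f_s+s^{-1}[f].
\end{equation}
For $j=0$ the cutoff errors are exponentially small. For $j\ge1$, \eqref{Lap} gives
\[
\Delta_zw+H\partial_nw+w^q=O_*(U_\mu/r^2)\quad\text{in }\cC.
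\]
Apply $\partial_n$, respectively $\mu^{-1}(z\cdot\nabla_z+m+2)$, and conjugate by $J^{1/2}$.
We have $\nabla_zH=O(1)$ and $\norm{U_\mu/\ell}_s\lesssim1$. If $n\ge5$, we also have
$|H|\lesssim g_0\lesssim\mu/s^2$ and $\norm{U_\mu/\mu}_s\lesssim1$. Thus $(\Delta_z+V)Z_j$ is
$O(s^{-2})$ in $L^2$, apart from a term $R_j$ containing the derivatives of $\chi_1$. Both
$\norm{|z|R_j}_s$ and $[Z_j]$ are $O(\mu^ms^{-n})$ for $j=1$, and $O(\mu^{m-1}s^{2-n})$ for
$j=2$. By the choice of $a$ these are $O(s^{-1})$, which proves \eqref{modes}.

\begin{lemma}\label{slice}
Let $f\in H^1(\RR^n)$ be $O(n-1)$-invariant and vanish on the ball $B_{s^2/4}(-s^2e_n)$.
Put $\alpha_j=\langle f,Z_j\rangle$ and
$\fe(f)=\fq(f)+C_1(\kappa_0^2\alpha_0^2+s^{-2}\sum\alpha_j^2)$. If $C_1=C_1(N,n)$ is large
and $s$ is small, then
\[
[f]^2\lesssim\fe(f),\qquad\norm f_s^2\lesssim\sum\alpha_j^2+s^3\fe(f).
\]
\end{lemma}

\begin{proof}
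Let $Z=\mu\partial_\mu U_\mu$ and $\eta=(\mu/s^2)^{n-2}$. Write
\[
f=\sum b_jZ_j+\tilde f,\qquad\tilde f=bZ+g,\qquad b=0\text{ if }n\ge5,
\]
with $g$ orthogonal in $L^2$ to $\fa Z_0$, $V_\mu\partial_nU_\mu$ and $V_\mu Z$. This is
possible because, after rescaling, the linear system for the coefficients tends to an
invertible triangular one. Let $G=\norm{\nabla g}$.

The form of $-\Delta-V_1$ is a compact perturbation of the Dirichlet form. It is positive,
hence coercive, on invariant functions satisfying the three limiting conditions. Since
$W=\chi V-V_\mu$ satisfies $\sup|z|^2|W|\to0$, Hardy's inequality gives
$\fq(g)\gtrsim G^2$.

When $n\le4$, the coefficient $b$ is controlled by the boundary condition. Indeed $g=-bZ$ on
the given ball, so $\eta b^2\lesssim G^2$ by Hardy's inequality. From \eqref{core},
$|WZ|\lesssim V_\mu\,s^{m(a-4)}((\mu+|z|)/s^2)^\nu$ on $\RR^n$. Thus $\int|W|Z^2$ and
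$\norm{|z|WZ}$ are $o(\eta)$. Moreover $\fq(Z,\cdot)=-\int WZ\,\cdot\,$, and
$[Z]^2\lesssim\eta$, $\norm Z_s^2\lesssim\eta s^4|\log s|$. In every dimension, therefore,
\begin{equation}\label{tilde}
\fq(\tilde f)\gtrsim G^2,\qquad[\tilde f]\lesssim G,\qquad
\norm{\tilde f}_s\lesssim s^{3/2}G.
\end{equation}

By \eqref{modes} and the symmetry of $\fq$, we have
$\kappa_0^2|\langle Z_j,Z_0\rangle|\lesssim s^{-2}$ for $j\ge1$. For $n\le4$, \eqref{modes}
with $f=Z$ gives $\kappa_0\langle Z,Z_0\rangle=o(\sqrt\eta)$. So
$\kappa_0\langle\tilde f,Z_0\rangle=o(G)$ in all cases. Expanding $\fq(f)$ with
\eqref{modes} and \eqref{tilde}, we obtain
\[
\fq(f)\ge cG^2-C\kappa_0^2b_0^2-Cs^{-2}\sum b_j^2.
\]
Taking the products of $f$ with the $Z_j$ gives
\[
\sum|b_j|\lesssim\sum|\alpha_j|+s^{3/2}G,\qquad
\kappa_0|b_0|\lesssim\kappa_0|\alpha_0|+o(1)\Big(G+s^{-1}\sum|b_j|\Big).
\]
Hence $G^2+s^{-2}\sum\alpha_j^2\lesssim\fe(f)$ for large $C_1$. The lemma follows from
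\eqref{modes} and \eqref{tilde}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{carl}]
Let $J$ be the Jacobian of $T_\delta$, $f=J^{1/2}\varphi\circ T_\delta$ and
$F=J^{1/2}(L\varphi)\circ T_\delta$. Then
\[
F=\operatorname{div}(\fg\nabla f)+(V+\tilde V)f,\qquad\fg=\mathrm{Id}+o(1).
\]
In $\cC$ we have $\fg(\nabla f,\nabla f)=A^{-2}(\partial_sf)^2+|\nabla_zf|^2$ and
$\tilde V=o(1)$. Outside $\cC$, both $V$ and $\tilde V$ are $o(d^{-2})$. Outside
$\cC\cup\cS$, $\fg=\mathrm{Id}$ and $\tilde V=0$. The ball in Lemma~\ref{slice} lies in
$\{p<0\}$, so the lemma applies on each slice to $f$, extended by zero. With
$\alpha_j(s)=\langle f,Z_j\rangle$, define
\begin{gather*}
\cF=\norm{r^{M+1}F},\qquad\cZ=M\norm{r^{M-1}f},\qquad
\cA^2=\int s^{2M}\Big(\kappa_0^2\alpha_0^2+\frac{M^2}{s^2}\sum\alpha_j^2\Big)dy,\\
\cE^2=\int r^{2M}|\nabla_yf|^2
+\int_{|z|>s^2/16}r^{2M}\Big(|\nabla_zf|^2+\frac{f^2}{|z|^2}\Big).
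\end{gather*}

\emph{Energy.} Let $\tilde r^2=r^2-\chi|z|^2$ and $f_M=\tilde r^Mf$. Then $\tilde r=s$ in
$\cC$, $\tilde r/r\to1$ and $|\nabla\tilde r|\lesssim1$. Testing the equation with
$\tilde r^{2M}f$ gives
\[
\int\fq(f_M)\,dy+\frac12\int|\nabla_yf_M|^2-o(1)\int[f_M]^2dy\lesssim\cF^2+\cZ^2.
\]
By Lemma~\ref{slice}, $\int\fe(f_M)dy\lesssim\cA^2+\cZ^2+\cF^2$, and consequently
\begin{equation}\label{c1}
\cE\lesssim\cA+\cZ+\cF,\qquad
M\norm{r^{M-1}f}_{L^2(|z|<s^2)}\lesssim\cA+Mr_0^{1/2}(\cA+\cZ+\cF).
\end{equation}

\emph{The coefficients $\alpha_j$.} Multiply the equation by $Z_j$ and integrate in $z$. By
\eqref{modes},
\[
|\alpha_j''+\kappa_j^2\alpha_j|\lesssim
\norm F_s+s^{-1}\norm{\partial_sf}_s+s^{-2}\norm f_s+s^{-1}[f].
\]
Each $\alpha_j$ has compact support in $s>0$. Integrate the derivative of
$s^{2M+k}(\alpha_j'^2+\kappa_j^2\alpha_j^2)$, and use $|s\kappa_j'|\lesssim\kappa_j$ and
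Hardy's inequality. For large $M$ we get, in $L^2(s^{k-1}ds)$,
\[
M\big(\norm{s^M\kappa_j\alpha_j}+M\norm{s^{M-1}\alpha_j}\big)\lesssim
\norm{s^{M+1}(\alpha_j''+\kappa_j^2\alpha_j)}.
\]
Therefore
\begin{equation}\label{c2}
M\cA\lesssim\cF+\cE+\cZ.
\end{equation}

\emph{The outer region.} For small $\tau>0$, let $\eta_\tau$ be a cutoff in $|z|/r$, equal to
$0$ for $|z|<\tau r$ and to $1$ for $|z|>2\tau r$. There is $\psi$, vanishing on
$\partial\Omega$ near $0$, with
\[
\Delta\psi=r^{2M-2}\eta_\tau f,\qquad
\sum_{i\le2}\norm{r^{i-M-1}\nabla^i\psi}\le C_M\norm{r^{M-1}\eta_\tau f}.
\]
In the half-space this follows from spherical harmonics and the Fourier transform in
$\log r$, because $M+1-N/2$ is not an integer. The Kelvin transform carries it to a fixed
neighborhood of $0$ in $\Omega$. For $r_0\ll\tau$, integration by parts gives
\[
\norm{r^{M-1}\eta_\tau f}^2=\int\eta_\tau\psi\,(F-Vf)
+\int\nabla\eta_\tau\cdot(\psi\nabla f-f\nabla\psi).
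\]
The function $\nabla\eta_\tau$ is $O(1/|z|)$, and is supported in $\{p<5\tau r\}$. A strip
$\{p<C\tau r\}$ fills a fraction $O(\tau)$ of each dyadic annulus. By the inequalities of
H\"older and Sobolev, the norm of $r^{-M}\nabla\psi$ over it is at most
$C_M\tau^{1/N}\norm{r^{M-1}\eta_\tau f}$. By Poincar\'e's inequality from the boundary, the
same holds for $r^{-M}\psi/(\tau r)$. Also $r^2V=o(1)\tau^{-2}$ on the support of
$\eta_\tau$. Finally, the norm of $r^{M-1}f$ over $\{s^2<|z|<2\tau r\}$ is at most
$2\tau\cE$. Thus
\begin{equation}\label{c3}
M\norm{r^{M-1}f}_{L^2(|z|>s^2)}\le C_M\big(\cF+\tau^{1/N}\cE+o(1)\tau^{-2}\cZ\big).
\end{equation}

Given $M$, choose $\tau$ and then $r_0$ small. By \eqref{c1} and \eqref{c3},
$\cE+\cZ\lesssim\cA+C_M\cF$. Then \eqref{c2} gives $M\cA\lesssim\cA+C_M\cF$, where the implied
constant does not depend on $M$. For $M\ge M_0$ we conclude that $\cZ\le C_M\cF$.
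\end{proof}

\begin{proof}[Proof of Theorem \ref{ThA}]
Take $M$ large as in Proposition~\ref{carl}, and $K=M+1$. By that proposition and the Riesz
representation theorem, there is a linear map $S$ on invariant functions such that
\[
\norm{r^{-M-1}Sg}\le C\norm{r^{1-M}g},\qquad\int(Sg)L\varphi=\int g\varphi
\]
for all the test functions $\varphi$ considered there. By averaging, the identity also holds
for those which are not invariant. Let $|g|\le r^M$. By elliptic regularity, $Sg$ is a strong
solution of $L(Sg)=g$ in $\Omega\cap B_{r_0}$ and vanishes on $\partial\Omega\setminus\{0\}$.
Since $\bar u^{q-1}\lesssim r^{-2a}$, estimates on balls of radius $r^a$ yield
\[
|Sg|+|\nabla Sg|\le Cr^{M-C_0}\quad\text{in }\Omega\cap B_{r_0/2},
\]
where $C_0$ depends only on $N$ and $n$.

Let $\cN(\phi)=(\bar u+\phi)_+^q-\bar u^q-q\bar u^{q-1}\phi$ and $\iota=\min(1,q-1)$.
Enlarging $C_0$, we have for $|\phi_i|\le1$
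\[
|\cN(\phi_1)-\cN(\phi_2)|\le Cr^{-C_0}(|\phi_1|+|\phi_2|)^\iota|\phi_1-\phi_2|.
\]
We may assume that $(1+\iota)(M-C_0)-C_0>M$. For small $r_1$, the map
\[
g\longmapsto-\mathbf 1_{B_{r_1}}\big(\Delta\bar u+\bar u^q+\cN(Sg)\big)
\]
is then a contraction of $\{|g|\le r^M\}$ for the norm $\sup r^{-M}|g|$. If $g$ is its fixed
point, $u=\bar u+Sg$ solves $-\Delta u=u_+^q$ in $\Omega\cap B_{r_1}$ and vanishes on
$\partial\Omega\setminus\{0\}$.

Since $|Sg|\le Cr^{M-C_0}p$ and $\bar u\gtrsim p$, we have $u=(1+o(1))\bar u>0$ near $0$. By
\eqref{pos}, $u\lesssim r^{-am}$ everywhere and $u\asymp r^{-am}$ at the points
$T_\delta(y,0)$. In a cone $\{x_N\ge\varepsilon r\}$ we have $P\to0$, so $u\asymp p$.
\end{proof}

\subsection{Finite energy and monotonicity}

From now on $\Omega$ is any smooth domain, $q>q_2$, and $u$ solves \eqref{P}. Only the
notation of Section~1 is kept; thus $k=N-2-2m>0$. By elliptic regularity, $u$ is $C^2$ up to
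$\partial\Omega\setminus\{0\}$.

\begin{proposition}\label{energy}
The function $|\nabla u|^2+u^{q+1}$ is integrable near $0$.
\end{proposition}

\begin{proof}
Take a small exterior ball tangent at $0$, and invert about the point of its boundary
opposite to $0$. This makes $\Omega$ strictly convex near $0$. So we may assume that
$-\Delta u=Ku^q$, with $K>0$ smooth, in a small smooth convex domain $D$ with
$0\in\partial D$. The function $u$ is continuous on $\overline D\setminus\{0\}$ and vanishes
on $\partial D\setminus\{0\}$ near $0$. Let $G$ be the Green operator of $D$ and
$\rho=\dist(\cdot,\partial D)$.

By the Riesz--Martin representation \cite{Do}, $\int u^q\rho<\infty$. The boundary trace of
$u$ has no atom at $0$, since the Poisson kernel is not in $L^q(\rho\,dx)$; see
\cite[Remark 2]{BPV1}. Let $\varphi(r)$ be a nonincreasing cutoff with small support, equal
to $1$ near $0$. Then $u=G[\varphi Ku^q]+u_3$. Near the support of $\varphi$, the function
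$u_3\ge0$ is $C^2$ up to $\partial D$ and vanishes there. By convexity
$x\cdot\nabla u_3\le0$ on this part of $\partial D$, so
\begin{equation}\label{u3}
x\cdot\nabla u_3+\tfrac{N-2}2u_3\le C\rho\quad\text{on the support of }\varphi.
\end{equation}

In the variables $t=\log r$, $\sigma=x/r$, put $v=r^{(N-2)/2}u$ and
\[
F=r^{(N+2)/2}\varphi Ku^q=\cK v^q.
\]
Since $q>q_2$, we have $\partial_t\log\cK\le-c<0$ where $\cK>0$. The usual test function
estimate $\int_{B_{\rho(x)/2}(x)}u^q\le C\rho(x)^{N-m-2}$ shows that the integral of $F$ over
$[t,t+1]\times S$ is $O(e^{kt/2})$, for each compact $S\subset S^{N-1}_+$. So for almost
every $\sigma$ and every $h>0$, the components of $\{t:F(t,\sigma)>h\}$ are bounded
intervals.

Fix $\lambda\in\RR$ and split $F=\int_0^\infty\mathbf 1_{\{F>h\}}dh$ as $F_1+F_2$. Here $F_1$
collects the intervals whose midpoint exceeds $\lambda$, and $F_2$ the others. Then $F_1$ is
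bounded and supported away from the origin. For $i=1,2$ let $u_i=G[r^{-(N+2)/2}F_i]$, and for
$i=1,2,3$ let $v_i=r^{(N-2)/2}u_i$. For a $C^1$ function $f$,
\begin{equation}\label{layer}
\iint F_1\,\partial_tf\,dt\,d\sigma
=\int d\sigma\int_0^\infty dh\sum\big(f(t_+,\sigma)-f(t_-,\sigma)\big),
\end{equation}
the sum running over the intervals $(t_-,t_+)$ which make up $F_1$.

Let $t>\lambda'\ge\lambda$. An interval with midpoint at most $\lambda$ which contains $t$
also contains $2\lambda'-t$. Hence $F_2(t,\sigma)\le F_2(2\lambda'-t,\sigma)$. As $D$ is
convex, the maximum principle in $D\cap\{t>\lambda'\}$ gives
$v_2(t,\sigma)\le v_2(2\lambda'-t,\sigma)$. Taking for $\lambda'$ the midpoints in
\eqref{layer}, we get $\iint F_1\partial_tv_2\le0$. Poho\v zaev's identity gives
\[
\iint F_1\partial_tv_1=-\frac12\int_{\partial D}|\nabla u_1|^2\,x\cdot\nu\le0,
\]
where $\nu$ is the outer normal. With \eqref{u3}, we conclude that
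$\iint F_1\partial_tv\le C\int u^q\rho$, uniformly in $\lambda$.

On the other hand, $v=(h/\cK)^{1/q}$ at $t_\pm$. Therefore
\[
v(t_+,\sigma)-v(t_-,\sigma)\ge\frac cq\int_{t_-}^{t_+}(h/\cK)^{1/q}dt.
\]
Insert this in \eqref{layer} and let $\lambda\to-\infty$. By monotone convergence,
$\iint Fv=\int\varphi Ku^{q+1}dx$ is finite. Since $G[\varphi Ku^q]\le u$, this potential
has finite Dirichlet energy.
\end{proof}

Let $\cL=\frac12|\nabla u|^2-\frac1{q+1}u^{q+1}$. The tensor
$T=\nabla u\otimes\nabla u-\cL\,\mathrm{Id}$ is divergence free in $\Omega$. Hence, for
$\varphi\in C_c^1(B_{r_0}\setminus\{0\})$,
\begin{equation}\label{rellich}
\int T(e_N,\nabla\varphi)=\frac12\int_{\partial\Omega}\varphi|\nabla u|^2\nu_N,
\end{equation}
and $\nu_N\le-1/2$ near $0$. For $x\in\overline\Omega$ near $0$ and $B_t=B_t(x)$, define
\begin{gather*}
\Theta(x,t)=t^{-k}\int_{B_t}(|\nabla u|^2+u^{q+1}),\qquad
P=t^{-k}\int_{B_t}u^{q+1},\qquad I=t^{-k-1}\int_{\partial B_t}u^2,\\
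J=t^{-k}\int_{\partial B_t}\Big(\partial_\nu u+\frac{mu}t\Big)^2,\qquad
E=t^{-k}\int_{B_t}\cL+\frac m2I.
\end{gather*}
If $x=0$ or $2t<|x|$, then, with primes denoting $t$-derivatives,
\begin{equation}\label{mono}
E=\frac{tI'}4+\frac Pn,\qquad|tI'|\le2(tIJ)^{1/2},\qquad E'\ge J-C\Theta(x,2t).
\end{equation}
The first two relations follow from
$\int_{B_t}(|\nabla u|^2-u^{q+1})=\int_{\partial B_t}u\,\partial_\nu u$ and the
Cauchy--Schwarz inequality. Poho\v zaev's identity gives, as in \cite{Pa},
\[
E'=J+\frac12t^{-k-1}\int_{\partial\Omega\cap B_t}|\nabla u(x')|^2\,(x'-x)\cdot\nu.
\]
Here $(x'-x)\cdot\nu\ge-C|x'-x|^2$, and \eqref{rellich} bounds the resulting boundary
integral. When $x=0$ we apply \eqref{rellich} on dyadic annuli; the errors due to a cutoff
at the origin tend to zero by Proposition~\ref{energy}.

\begin{lemma}\label{eps}
$\Theta(x,t)$ is bounded for small $|x|$ and $t$. There is $\varepsilon_0>0$ such that, if
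$2t_0\le|x_0|\le\varepsilon_0$ and $\Theta(x_0,t_0)\le\varepsilon_0$, then
$u\le Ct_0^{-m}$ in $B_{t_0/4}(x_0)$.
\end{lemma}

\begin{proof}
The trace and H\"older inequalities give
$I\lesssim\Theta^{2/(q+1)}+\Theta^{1/2+1/(q+1)}$, and both exponents are less than $1$.
Integrating the first relation of \eqref{mono} over $[t,2t]$ gives
$P(x,t)\lesssim\sup_{[t,2t]}E^++I(x,t)$. Hence $\Theta(x,t)\lesssim1+\sup_{[t,2t]}E^+$. By the
last relation of \eqref{mono}, for $t\le t_1/2$,
\[
\Theta(x,t)\lesssim1+\Theta(x,t_1)+\int_t^{t_1}\Theta(x,2\tau)\,d\tau.
\]
For small $t_1$ the integral can be absorbed, so $\Theta(x,t)\lesssim1+\Theta(x,2t_1)$. Use
this first with $x=0$, then with $t_1=|x|/4$. This proves the first assertion.

Now let $x\in\overline\Omega\cap B_{t_0/2}(x_0)$. Then $E(x,t_0/4)$ is small with
$\varepsilon_0$, and $E(x,0^+)=0$ because $u$ is Lipschitz near $x$. By \eqref{mono}, both
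$\sup|E|$ and $\int J\,dt$ over $(0,t_0/4)$ are small. Since $I$ is bounded, the first two
relations of \eqref{mono} show that $P(x,t)$ is small for all $t\le t_0/8$.

Suppose that the maximum of $(t_0/2-|x-x_0|)\,u(x)^{1/m}$ exceeds $4$, and let it be attained
at $x_1$. Then $\lambda=u(x_1)^{-1/m}<t_0/8$, and $u\le2^mu(x_1)$ in $B_{2\lambda}(x_1)$.
Gradient estimates up to the boundary give $P(x_1,\lambda)\ge c>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThB}]
Let $r_j\to0$ and $u_j(x)=r_j^mu(r_jx)$. By Lemma~\ref{eps}, a subsequence converges weakly
in $H^1_{\rm loc}\cap L^{q+1}_{\rm loc}(\RR^N)$. The limit $v$ solves the equation weakly in
$\RR^N_+$ and vanishes outside. By \eqref{mono}, $J(0,\cdot)$ is integrable at $0$. Hence
$v=r^{-m}\omega(\sigma)$.

\emph{The convergence is strong.} Test the equations with $u_j\varphi$ and $v\varphi$. This
shows that, along a subsequence,
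\[
|\nabla u_j|^2\rightharpoonup|\nabla v|^2+\mu,\qquad u_j^{q+1}\rightharpoonup v^{q+1}+\mu
\]
with the same measure $\mu\ge0$. By Lemma~\ref{eps}, $\mu(B_t(x))\le Ct^k$, so $\mu$ vanishes
on $\mathcal H^k$-null sets. Let $\Theta_v$ and $E_v$ denote the quantities above for $v$.
Passing to the limit in \eqref{mono}, for $x\ne0$ in $\overline{\RR^N_+}$ the function
\[
t\longmapsto E_v(x,t)+\frac{\mu(B_t(x))}{n\,t^k}
\]
is nondecreasing for small $t$ outside a countable set. As $v$ has locally finite energy,
$\Theta_v(x,t)\to0$ as $t\to0$ for $\mathcal H^k$-almost every $x$, and then $E_v(x,t)\to0$.
So $\lim_{t\to0}t^{-k}\mu(B_t(x))$ exists and is finite for $\mu$-almost every $x$. If it is
zero at such a point, Lemma~\ref{eps} bounds $u_j$ near $x$, and $x$ is not in the support of
$\mu$.

Marstrand's theorem \cite[Theorem 14.10]{Ma} states that a Radon measure can have a positive
finite $k$-density on a set of positive measure only if $k$ is an integer. Thus $\mu=0$.

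\emph{The case $q<q_3$.} Here $k<1$. By homogeneity, $\Theta_v(x,t)\le Ct^{1-k}$ for $|x|=1$.

\emph{The case $q>q_3$.} Here $k>1$, and we show that $v=0$ by a weak form of the spherical
Poho\v zaev identity of \cite{BPV1}. Let $T_v$ be the tensor of $v$. By \eqref{rellich} and
strong convergence, $\int T_v(e_N,\nabla\varphi)\le0$ for radial $\varphi\ge0$ compactly
supported away from $0$. Since
$\int\varphi'r^{k-1}dr=-(k-1)\int\varphi r^{k-2}dr$, this means
\[
\int_{S^{N-1}_+}T_v(e_N,\sigma)\,d\sigma\ge0.
\]
On the unit sphere, $\partial_rv=-m\omega$ and
$\partial_Nv=-m\omega\sigma_N+\nabla'\omega\cdot\nabla'\sigma_N$. Testing \eqref{sphere} with
$\omega\sigma_N$ gives
\[
\int\omega^{q+1}\sigma_N
=\int\Big(|\nabla'\omega|^2+\big(\tfrac{N-1}2+m(N-2-m)\big)\omega^2\Big)\sigma_N.
\]
Substituting, we find
\[
\int_{S^{N-1}_+}T_v(e_N,\sigma)\,d\sigma
=-\frac1n\int_{S^{N-1}_+}\Big(|\nabla'\omega|^2+\frac{m(N-1)}2\omega^2\Big)\sigma_N\,d\sigma.
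\]
Hence $\omega=0$.

\emph{Conclusion.} In both cases $\Theta_v(x,t)\to0$ uniformly for $|x|=1$. By strong
convergence and Lemma~\ref{eps}, $u_j$ is bounded on the unit sphere. The sequence $r_j$ was
arbitrary, so \eqref{bound} holds.

The functions $r^mu(r\,\cdot)$ are now uniformly Lipschitz on the sphere. Their limit set as
$r\to0$ is connected and consists of nonnegative solutions of \eqref{sphere}. By the
uniqueness theorem of \cite{BPV2} it is $\{0\}$ or $\{\omega_0\}$, and it is $\{0\}$ if
$q>q_3$. The second alternative is \eqref{limit}.

In the first alternative $u=o(r^{-m})$. For any small $\kappa>0$, the zero extension of $u$
then satisfies $-\Delta u\le\kappa(N-2-\kappa)r^{-2}u$ in a punctured ball. Compare it with
$Cr^{-\kappa}+\varepsilon r^{2-N+\kappa}$ and let $\varepsilon\to0$, which gives
$u\le Cr^{-\kappa}$. So $u^q$ belongs to every $L^t$, $t<\infty$, near $0$. As $u\in H^1$,
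elliptic regularity shows that $u$ is continuous at $0$.
\end{proof}

\end{document}
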